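# Equilibrium States for Weyl Chamber Flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop the thermodynamic formalism of regular elements of Weyl chamber flows on compact quotients, in every rank and for all Hölder potentials. Each potential has at most one ergodic equilibrium state that has positive entropy and is not carried by a closed orbit of a proper subgroup. This measure has full support and is Bernoulli. Nothing is assumed about the size of the potential or its behavior along the center. In rank one, and for lattices coming from division algebras of prime degree, positive entropy is the only requirement.

## 1. Introduction and Main Results

Let $f$ be a homeomorphism of a compact metric space, and let $\varphi$ be a continuous potential with Birkhoff sums $S_n\varphi$. By the variational principle, the topological pressure is
$$P(\varphi)=\sup_\mu\Big(h_\mu(f)+\int\varphi\,d\mu\Big),$$
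where $\mu$ runs over the invariant probabilities. A measure attaining the supremum is an *equilibrium state*. The model result is the following.

**Theorem** (Sinai, Ruelle, Bowen; see [Bo1]). *For a topologically mixing Anosov diffeomorphism, every Hölder potential has exactly one equilibrium state. It has full support and is Bernoulli.*

Carrasco and Rodriguez Hertz [CRH] sought a counterpart for Anosov actions of higher rank, whose regular elements are center isometries. They obtained it for potentials constant on center leaves and for the geometric potential. For other potentials, the Birkhoff sums of two points on one center leaf may drift apart linearly. They also showed that the conformal measures underlying their construction need not exist.

We treat arbitrary Hölder potentials for the basic Anosov actions, the Weyl chamber flows. These have dense center leaves, so a potential constant on center leaves is constant.

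Throughout, $G$ is a connected semisimple Lie group with trivial center and no compact factors, and $\Gamma$ is a torsion-free irreducible cocompact lattice. Let $A=\exp\mathfrak a$ be a maximal split torus, of dimension $r$, and let $MA$ be its centralizer, with $M$ compact. Put
$$Y=\Gamma\backslash G,\qquad X=Y/M,\qquad \pi:Y\to X .$$
Fix a regular element $a\in A$, and write $f(x)=xa$ on both spaces. When $r=1$, the map $f$ on $X$ is a time-$t$ map of a geodesic flow.

**Definition.** An ergodic measure $\mu$ on $X$ is *exceptional* if either

- $h_\mu(f)=0$, or
- $r\ge2$ and $\mu$ is carried by $\pi(xL)$, where $xL$ is a closed orbit of a proper algebraic subgroup $L$ containing $a$.

**Theorem A.** *Every Hölder potential $\varphi:X\to\mathbb R$ has at most one ergodic equilibrium state that is not exceptional. Such an equilibrium state has full support and is isomorphic to a Bernoulli shift.*

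**Corollary A.** *Every Hölder potential has at most one ergodic equilibrium state with positive entropy and full support. If $h_\mu(f)+\int\varphi\,d\mu<P(\varphi)$ for every exceptional $\mu$, then $\varphi$ has exactly one equilibrium state, and it is Bernoulli.*

**Corollary B.** *Suppose that $r=1$, or that $G=\mathrm{SL}_p(\mathbb R)$ and $\Gamma$ is an arithmetic subgroup of the norm-one group of a central division algebra over $\mathbb Q$ of odd prime degree $p$. Then every Hölder potential has at most one ergodic equilibrium state of positive entropy. If $P(\varphi)>\max_\mu\int\varphi\,d\mu$, then the equilibrium state is unique, fully supported and Bernoulli.*

We do not decide whether exceptional equilibrium states actually occur.

The main tool applies to all non-exceptional measures, whether or not they are equilibrium states. Let $U^+$ and $U^-$ be the unstable and stable horospherical subgroups of $a$. Nearby points of $Y$ satisfy $y=x\,u\,m\exp(t)\,v$ with small $u\in U^+$, $m\in M$, $t\in\mathfrak a$ and $v\in U^-$. We call $\tau(x,y)=t$ their *center displacement*.

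**Theorem B.** *Let $\nu$ be an ergodic measure on $Y$ whose projection is not exceptional. There are $\kappa>0$ and a countable partition mod 0 of $Y$ into small Borel sets $E$ such that*
$$\Big|\int_E\!\int_E e^{i\langle\zeta,\tau(x,y)\rangle}\phi(x)\psi(y)\,d\nu(x)\,d\nu(y)\Big|\le C_E(1+|\zeta|)^{-\kappa}\|\phi\|_2\|\psi\|_2\tag{1.1}$$
*for all $\zeta\in\mathfrak a$ and $\phi,\psi\in L^2(\nu)$.*

Here is the idea behind Theorem A. Joining two orbit segments of length $N$ creates a center displacement. To preserve Birkhoff sums, the displacement must be at most some $\delta$ that is polynomially small in $N$. Theorem B shows that this requirement costs a factor $\delta^{r+o(1)}$. It also shows that the measure has $\delta^{-r+o(1)}$ distinguishable positions along the center, which pays for the cost. The net loss of free energy is $o(\log N)$, while the position of the junction carries entropy $\log N$. So the junction must be statistically undetectable, and this gives all three conclusions.

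**Comparison with other works.** Climenhaga, Pesin and Zelerowicz [CPZ] prove uniqueness for potentials whose Birkhoff sums stay a bounded distance apart along center-stable plaques. Spatzier and Visscher [SV] treat isometric extensions with potentials constant on fibers. SRB measures and measures of maximal entropy of Anosov actions are studied in [GGW] and [Hu]. We know of no published uniqueness theorem for our maps that covers potentials without the bounded-distance property.

Several ideas below are borrowed.

- The induction on scales in Theorem B is that of Dyatlov and Jin [DJ], which builds on Dolgopyat [D]; see also [BLT]. Here the measures have no regularity and the scaling is anisotropic.
- Comparing the cost of a junction with the entropy of its position is Landau's argument for one-dimensional systems. Pavlov [P] used it to prove uniqueness for expansive systems with sublogarithmic gluing.
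- The Diophantine use of approximate stabilizers in Section 3 is in the spirit of Hochman and Solomyak [HS] and of Einsiedler and Lindenstrauss [EL2].

**Organization of the rest of the article.** Section 2 collects facts about conditional measures. Section 3 attaches a semisimple subgroup to each measure of positive entropy. Section 4 proves Theorem B, and Section 5 uses it to glue orbits. Theorem A is proved in Section 6 and the corollaries in Section 7.

## 2. Measures along the invariant foliations

**Notation.** Constants $C,c>0$ may change from line to line, but do not depend on points or on asymptotic parameters. Shannon entropy and mutual information are denoted by $\mathsf H$ and $\mathsf I$. One quantity *almost determines* another if, for each value of the first, the second takes at most $C$ values.

### 2.1. Local structure and codes

Put $Z=MA$ and $P^\pm=ZU^\pm$. Fix a left-invariant metric on $G$ that is right $M$-invariant and makes the root spaces orthogonal. Choose $\lambda<1$ such that $\mathrm{Ad}(a)$ contracts $\mathfrak u^+$, and $\mathrm{Ad}(a^{-1})$ contracts $\mathfrak u^-$, by the factor $\lambda$. Let $U^\pm_s$ be the exponential of the ball of radius $s$.

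On the open set $\Omega=U^+ZU^-$ define $\tau(u\,m\exp(t)\,v)=t$. Then
$$\tau(uzgz'v)=\tau(z)+\tau(g)+\tau(z')\qquad(u\in U^+,\ z,z'\in Z,\ v\in U^-).$$
Let $o^\pm$ be the base points of the flag manifolds $\mathcal F^\pm=G/P^\mp$, and write $g^\pm=go^\pm$.

Fix $0<\rho\ll\rho_0$, both much smaller than the injectivity radius. Two points of $Y$ are *$n$-close* if their orbits stay within distance $\rho_0$ during $[0,n]$. In that case
$$f^jx'=f^jx\cdot u_jzv_j,\qquad d(u_j,e)\le C\lambda^{n-j},\quad d(v_j,e)\le C\lambda^j,\tag{2.1}$$
where $z\in Z$ does not depend on $j$.

Take a finite Borel partition $\mathcal P$ of $Y$ into sets of diameter less than $\rho$, and lift each of them isometrically to $G$. Denote the lift of $x$ by $\tilde x$, and define $\gamma_n(x)\in\Gamma$ by
$$\tilde x a^n=\gamma_n(x)\,\widetilde{f^nx}.$$
The *$n$-code* of $x$ is $(\mathcal P(x),\gamma_n(x),\mathcal P(f^nx))$. Let $\mathcal C_n$ be the finite partition by $n$-codes, and put $\mathcal C_{-n}=f^n\mathcal C_n$.

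If $x$ and $x'=xg$ have the same $n$-code, then $g$ and $a^{-n}ga^n$ both have size $O(\rho)$. Their orbits therefore stay $O(\rho)$ apart, and $d(\tilde x^+,\tilde x'^+)\le C\lambda^n$. Conversely, the points $n$-close to a given point have at most $C$ codes.

### 2.2. Conditional measures

**Standing hypotheses for Sections 2–4:** $\nu$ is an ergodic invariant probability on $Y$, and $h=h_\nu(f)$.

Choose $\mathcal P$ so that the $s$-neighborhood of its boundary has measure $O(s)$. There are then measurable partitions $\xi^\pm$ that refine $\mathcal P$, are subordinate to the $U^\pm$-orbits, and are refined by $f^{\mp1}\xi^\pm$ ([LS], [EL1, §7]).

Let $\nu_x^\pm$ be the conditional measures. We also regard them as measures on $U^\pm$ through $u\mapsto xu$. They are normalized restrictions of the leafwise measures.

The atoms of $f^{\mp j}\xi^\pm$ are the *atoms of generation $j$*. Each splits mod 0 into countably many atoms of the next generation. The conditional measure on the unstable atom of generation $j$ through $x$ is the image of $\nu^+_{f^jx}$ under $u\mapsto xa^jua^{-j}$. All statements below have counterparts for $f^{-1}$.

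For almost every $x$, the leafwise measure of $a^nU_s^+a^{-n}$ is $e^{-nh+o(n)}$ [EL1, Theorem 7.6]. Together with the Shannon–McMillan–Breiman theorem for $\mathcal C_1$, this gives
$$\nu(\mathcal C_n(x))\ge e^{-nh-o(n)},\qquad \nu^+_x\{x':x'\text{ is $n$-close to }x\}\le e^{-nh+o(n)}.\tag{2.2}$$
If the second bound is uniform on a set $E$, integration yields
$$\nu(E\cap D)\le e^{-nh+o(n)}\qquad\text{for all }D\in\mathcal C_n.\tag{2.3}$$

The horosphere $\tilde xU^+$ and the element $\gamma_n(x)$ together determine $\widetilde{f^nx}\,U^+$. Hence $\mathsf H(\gamma_n\mid\tilde xU^+)$ is subadditive in $n$. Its growth rate is at least $h$, by the leafwise estimate and Fatou's lemma. Therefore
$$\mathsf H(\gamma_n\mid \tilde xU^+)\ge nh\qquad\text{for all }n.\tag{2.4}$$

We will use the following consequence of Poincaré recurrence.

**(R)** If $\theta$ is a measurable map from $Y$ to a Grassmannian of a representation of $a$ that is diagonalizable with positive eigenvalues, and $\theta(fx)=a^{-1}\theta(x)$, then $\theta$ is almost everywhere equal to a point fixed by $a$.

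The next lemma is essentially known; compare [EK].

**Lemma 2.1.** *There are connected subgroups $L^\pm\subset U^\pm$, normalized by $a$, such that for almost every $x$ the measure $\nu_x^\pm$ is carried by $L^\pm$ and vanishes on its proper algebraic subsets.*

*Proof.* The least dimension $d$ of an algebraic subset of $U^+$ charged by the leafwise measure is an invariant function, hence constant. At each point there are countably many charged irreducible sets of dimension $d$, and their pairwise intersections are null. So the invariant set of those $x$ for which exactly one of them, $V_x$, contains $e$ has positive, hence full, measure.

We have $V_{fx}=a^{-1}V_xa$. Apply (R) to the spaces of polynomials of bounded degree vanishing on $V_x$. It follows that $V_x=V$ is constant and normalized by $a$. Moreover, $V_{xu}=u^{-1}V_x$ for almost every $u\in V$, and these $u$ are Zariski dense in $V$. Hence $V$ is a subgroup $L^+$.

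Finally, $\nu^+_{f^jx}(L^+)$ is the relative measure of $xL^+$ in the atom of generation $j$. It tends to 1 by martingale convergence, so it equals 1 by stationarity. ∎

Write $d^\pm=\dim L^\pm$. Both are positive if $h>0$.

**Lemma 2.2.** *For every $D$ there are $\kappa>0$ and sets $E_1$, of measure arbitrarily close to 1, with the following property. For almost all $x,y$, every $\epsilon>0$, and every polynomial $p$ on $\mathfrak l^+\times\mathfrak l^-$ of degree at most $D$ and norm one,*
$$\nu^+_x\times\nu_y^-\{(u,v):\ xu,\,yv\in E_1,\ |p(\log u,\log v)|<\epsilon\}\le C\epsilon^\kappa .$$

*Proof.* First consider polynomials $p$ on $L^+$. The functions $p_{u,j}(u')=p(ua^ju'a^{-j})$ lie in a fixed finite-dimensional space of polynomials. For bounded $u$ they satisfy $\|p_{u,j}\|\ge ce^{-Cj}$.

Call $y$ *good* if $\nu_y^+\{|q|\le2\beta\}\le\frac12$ for every unit vector $q$ of that space. By Lemma 2.1 and compactness, good points have measure greater than $0.9$ when $\beta$ is small. Choose $m$ so that such a $q$ oscillates by less than $\beta$ on each atom of generation $m$.

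Suppose that $\epsilon\le\beta ce^{-Cj}$, and that an atom of generation $j$ contains a point whose $f^j$-image is good. Then its sub-atoms of generation $j+m$ that meet $\{|p|<\epsilon\}$ have total relative measure at most $\frac12$.

Let $E_1$ consist of the points whose orbits are good at no fewer than half of the times $j<J$, for every $J\ge J_0$. Take $J=\lfloor c'|\log\epsilon|\rfloor$ with $c'$ small. Each point of $E_1$ has at least $J/2m$ good times in some residue class mod $m$. Applying the preceding observation successively along each class gives the bound $m2^{-J/2m}$, as required.

The same argument works on $L^-$. For two variables, view $p$ as a polynomial in $v$. One of its coefficients has norm at least $c$. Discard the $u$ at which this coefficient is smaller than $\sqrt\epsilon$, and apply the one-variable bound in $v$. ∎

## 3. The subgroup attached to a measure of positive entropy

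For a real Lie algebra $\mathfrak k$, let $s(\mathfrak k)$ be the largest dimension of a semisimple subalgebra without compact ideals. If $\mathfrak k$ is reductive, this is the dimension of $\mathfrak k^{nc}$, the sum of its noncompact simple ideals. An inclusion of reductive algebras induces an inclusion of these subalgebras.

**Theorem 3.1.** *Suppose $h>0$. There are $g_0\in G$ and a nontrivial connected semisimple subgroup $H$ without compact factors, normalized by $a$, such that:*

1. *$\nu$ is carried by the orbit $\Gamma g_0\mathrm N_G(H)$;*
2. *$\mathrm{Ad}(g_0)\mathfrak h=\mathfrak k^{nc}$, where $K$ is the Zariski closure of a subgroup of $\Gamma$;*
3. *$H\cap U^\pm\subset L^\pm$.*

For $G=\mathrm{PSL}_2(\mathbb R)$ we can take $H=G$, so we exclude this case. Fix a rational structure on $\mathfrak g$ for which $\mathfrak a$ is rational. By Weil's local rigidity theorem [W], we may conjugate $\Gamma$ so that $\mathrm{Ad}(\Gamma)$ has entries in a number field. Elements of $\Gamma$ within distance $l$ of $e$ then have entries of logarithmic height $O(l)$.

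We use two classical results.

- A tuple in $G$ with closed conjugation orbit generates a group with reductive Zariski closure [Ri]. This applies to all tuples in $\Gamma$, since $\Gamma$ is discrete and cocompact.
- A reductive algebraic subgroup of a real semisimple group is stable under some Cartan involution [Mo].

We also use the basic facts of semialgebraic geometry [BCR].

### 3.1. An equivariant map with zero-dimensional image

Embed $\mathcal F^\pm$ equivariantly in $\mathbb P(W)$, using a Plücker embedding followed by a Veronese map. Let $W^\pm$ be the span of $L^\pm o^\pm$. If the Veronese degree is large, then $\mathbb P(W^\pm)\cap U^\pm o^\pm=L^\pm o^\pm$.

Regard $\sigma_0=(W^+,W^-)$ as a point of a product $\mathcal G$ of two Grassmannians, and let $Q\subset G$ be its stabilizer. Then $a\in Q$ and $Q\cap U^\pm\subset L^\pm$. Put $s=s(\mathfrak q)$ and $\sigma(x)=\tilde x\sigma_0$. We have
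$$\gamma_n(x)\,\sigma(f^nx)=\sigma(x).\tag{3.1}$$

**Lemma 3.2.** *There are sets $E$, of measure arbitrarily close to 1, such that $\sigma(E)$ can be covered by $e^{o(p)}$ balls of radius $e^{-p}$ as $p\to\infty$.*

*Proof.* By symmetry it suffices to treat $\tilde xW^+$. Let $E_2$ be a set of large measure on which (2.2) is uniform. Then
$$\nu_x^+(E_2\cap D)\le e^{o(n)}\nu(D)\qquad(D\in\mathcal C_n).$$

Put $q=\dim W^+$. By Lemma 2.1, the flags $\tilde x_1^+,\dots,\tilde x_q^+$ span $\tilde xW^+$ for $(\nu_x^+)^q$-almost every tuple. Call a tuple in $E_2\cap\xi^+(x)$ *robust* if unit vectors representing its flags have wedge product of norm at least $\beta$. For small $\beta$, the set $E$ of those $x\in E_2$ whose robust tuples have measure at least $\beta$ fills almost all of $E_2$.

For $x\in E$, let $T_x\subset Y^q$ be the union of the products of atoms of $\mathcal C_n$ that contain a robust tuple for $x$. Then $\nu^q(T_x)\ge e^{-o(n)}$. If $T_x$ meets $T_{x'}$, then $d(\tilde xW^+,\tilde x'W^+)\le C\lambda^n$. So any family of these subspaces that is separated at scale $2C\lambda^n$ has $e^{o(n)}$ members. ∎

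### 3.2. Approximate stabilizers

For $\sigma\in\mathcal G$ put
$$S_\sigma(l,p)=\{\gamma\in\Gamma:\ d(e,\gamma)\le l,\ d(\gamma\sigma,\sigma)\le e^{-p}\}.$$
Let $K_\sigma(l,p)$ be the Zariski closure of the group generated by this finite set. It is reductive.

Let $\mathcal V\subset\mathcal G$ be the set of points fixed by $a$ whose stabilizer $Q'$ satisfies
$$\dim(\mathfrak q'\cap\mathfrak u^\pm)\le d^\pm,\qquad s(\mathfrak q')=s.$$
This set contains $\sigma_0$. It is semialgebraic over the real algebraic numbers, because the eigenspaces of $a$ are sums of weight spaces of $A$.

**Lemma 3.3.** *There is $R_0$ with the following property. Let $x\in Y$, let $l$ be large, and let $p\ge R_0l-1$. Then there are $g'\in G$ and $\sigma'\in\mathcal V$, within $e^{-l}$ of $\tilde x$ and $\sigma_0$ respectively, such that $K_{\sigma(x)}(l,p)$ fixes $g'\sigma'$.*

*Proof.* Choose a compact subset $\mathcal V_0\subset\mathcal V$ that contains $\sigma_0$ and is semialgebraic over the real algebraic numbers. Embed $G\times\mathcal G$ in a Euclidean space by matrices, and use the induced distance on $\mathcal G$. Choose a rational number $\epsilon\asymp e^{-l}$, sufficiently small, and a rational point $b$ within $\epsilon$ of $(\tilde x,\sigma_0)$. Both can be taken of logarithmic height $O(l)$.

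Preserving a subspace is a linear condition in $\mathrm{End}(W)$. It therefore suffices to treat $k=(\dim W)^2$ elements $\gamma_i$ of $S_{\sigma(x)}(l,p)$ that span the same subspace of $\mathrm{End}(W)$ as the whole set. Put
$$\Delta=\min\Big\{\max_i d(\gamma_ig'\sigma',g'\sigma'):\ (g',\sigma')\in G\times\mathcal V_0,\ |(g',\sigma')-b|\le\epsilon\Big\}.$$
Then $\Delta\le e^{-p}$.

On the other hand, $\Delta$ is a fixed semialgebraic function of $(\gamma_1,\dots,\gamma_k,b,\epsilon)$, defined over the real algebraic numbers. By quantifier elimination, its value is a root of a nonzero polynomial of bounded degree, whose coefficients lie in a fixed number field and have logarithmic height $O(l)$. Liouville's inequality gives $\Delta=0$ or $\Delta\ge e^{-Cl}$. Take $R_0>C+1$. ∎

**Lemma 3.4.** *Let $Q'$ be the stabilizer of a point of $\mathcal V$, and let $K'\subset Q'$ be a reductive algebraic subgroup with $s(\mathfrak k')<s$. Then*
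$$\{(ko^+,k^{-1}o^-):k\in K'\cap\Omega\}$$
*lies in a semialgebraic set of dimension less than $d^++d^-$, whose complexity is bounded independently of $Q'$ and $K'$.*

*Proof.* Let $\bar{\mathfrak q}$ be the largest semisimple quotient of $\mathfrak q'$ without compact ideals. The image $\bar{\mathfrak k}$ of $\mathfrak k'$ is a proper subalgebra. Choose a Cartan decomposition $\bar{\mathfrak q}=\mathfrak c\oplus\mathfrak s$ whose involution preserves the image of $K'$ in $\mathrm{Aut}(\bar{\mathfrak q})$. Then $\bar{\mathfrak k}\cap\mathfrak s\ne\mathfrak s$.

We define a $K'$-invariant quadratic form $\Phi$ on $\bar{\mathfrak q}$.

- If $\bar{\mathfrak k}\cap\mathfrak s$ is not $\mathfrak c$-invariant, let $\Phi(w)$ be the Killing square of the orthogonal projection of $w$ to $\bar{\mathfrak k}$.
- Otherwise $\bar{\mathfrak k}\cap\mathfrak s$ is the $\mathfrak s$-part of a proper ideal, and $K'$ acts on the complementary ideal through a compact group. Let $\Phi$ be the pullback of an invariant positive definite form on that complement.

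In both cases $\Phi$ is nonconstant on the adjoint orbit of some $w\in\mathfrak s$.

The element $\log a$ belongs to $\mathfrak q'$. Its centralizer in $\bar{\mathfrak q}$ is the image of $\mathfrak q'\cap\mathfrak z$, so it is the sum of a compact algebra and an abelian one. This centralizer contains a maximal split abelian subalgebra of $\bar{\mathfrak q}$, which must be central in it. Conjugating $w$ into that subalgebra, we may assume that $(Q'\cap Z)^\circ$ fixes $w$.

Let $\hat K\supset K'$ be the stabilizer of $\Phi$ in $Q'$. It has bounded complexity. The function $q\mapsto\Phi(qw)$ on $Q'^\circ$ is analytic and nonconstant. It is invariant on the left under $\hat K^\circ$ and on the right under $(Q'\cap Z)^\circ$. So no double coset of these two groups is open. Consequently, for every $q\in Q'^\circ$, the $\hat K$-orbit of $q(o^+,o^-)$ has dimension less than $\dim\mathfrak q'/(\mathfrak q'\cap\mathfrak z)\le d^++d^-$.

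Let $k=uzv\in\hat K\cap\Omega$. The set $(Q'\cap U^+)o^+$ is a neighborhood of $o^+$ in the orbit $Q'o^+$, and $a^nuo^+\to o^+$ within that orbit. Hence $u\in Q'\cap U^+\subset Q'^\circ$.

The differential of $k\mapsto(ko^+,k^{-1}o^-)$ on $\hat K$ has kernel $\hat{\mathfrak k}\cap\mathrm{Ad}(k)\mathfrak p^-\cap\mathfrak p^+$. This is the stabilizer algebra of $(ko^+,o^-)=u(o^+,o^-)$. The rank is therefore less than $d^++d^-$ everywhere on $\hat K\cap\Omega$, and the image of $\hat K\cap\Omega$ is the required set. ∎

**Proposition 3.5.** *If $R_0$ is large enough, then for every $R\ge R_0$, almost every $x$ and all large integers $l$,*
$$s\big(\mathfrak k_{\sigma(x)}(l,Rl)\big)=s>0 .$$

*Proof.* Write $p=Rl$ and $K=K_{\sigma(x)}(l,p)$. Lemma 3.3 gives $s(\mathfrak k)\le s$.

*Step 1: a large family of orbit segments.* Let $E_1$ be given by Lemma 2.2, for a degree $D$ depending only on the complexity bound of Lemma 3.4. By Borel–Cantelli, almost every $x\in E_1$ satisfies $\nu(E_1\cap\mathcal C_{\pm n}(x))\ge n^{-2}\nu(\mathcal C_{\pm n}(x))$ for large $n$. We can thus choose $E\subset E_1$, of nearly the same measure, that satisfies Lemma 3.2 and (2.3), and on which
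$$\nu(E_1\cap\mathcal C_{\pm n}(x))\ge e^{-nh-o(n)}\quad\text{uniformly.}\tag{3.2}$$

Fix a small $c_0>0$. By the ergodic theorem for $f^2$, there is $E'\subset E$, of nearly the same measure, such that for all large $l$ each point of $E'$ returns to $E$ at some time $2n$ with $c_0l\le n\le2c_0l$.

Partition $\sigma(E)$ into $e^{o(l)}$ pieces of diameter at most $e^{-2p}$. By Borel–Cantelli, for almost every $x\in E'$ the piece containing $\sigma(x)$ has a preimage in $E'$ of measure at least $e^{-o(l)}$. The pigeonhole principle now gives one value of $n$ and a set $F\subset E\cap f^{-2n}E$ such that:

- $\nu(F)\ge e^{-o(l)}$;
- each of $F$ and $f^{2n}F$ lies in a single element of $\mathcal P$;
- $\sigma(F)$ lies in the piece containing $\sigma(x)$, and $\sigma(f^{2n}F)$ lies in a single piece.

Fix $x_1\in F$. For $x'\in F$ put $\gamma(x')=\gamma_{2n}(x')\gamma_{2n}(x_1)^{-1}$. If $c_0$ is small, (3.1) shows that $\gamma(x')\in S_{\sigma(x)}(l,p)$. By (2.3), these elements take at least $e^{2nh-o(n)}$ different values.

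*Step 2: $s(\mathfrak k)>0$.* Otherwise, by Mostow's theorem, $K$ preserves a flat of dimension at most $r$ in the symmetric space. Projection to this flat does not increase distances, and $\Gamma$-orbits are uniformly separated. So $\Gamma\cap K$ has at most $Cl^r$ elements within distance $l$ of $e$. This contradicts Step 1.

*Step 3: $s(\mathfrak k)\ge s$.* Suppose not. For $R_0$ large we have $S_{\sigma(x)}(l,p)\subset S_{\sigma(x_1)}(l,p-1)$. Apply Lemma 3.3 at $x_1$, and then Lemma 3.4 to $K'=g'^{-1}Kg'$. Let $\mathcal S$ be the resulting semialgebraic set.

For $x'\in F$, write $\tilde x'=\tilde x_1b$ and $\widetilde{f^{2n}x'}=\widetilde{f^{2n}x_1}\,b'$, with $b,b'$ small. Then
$$\tilde x_1^{-1}\gamma(x')\tilde x_1=b\,a^{2n}b'^{-1}a^{-2n}.$$
Since $d(g',\tilde x_1)\le e^{-l}$ and $c_0$ is small, the element $k=g'^{-1}\gamma(x')g'\in K'$ satisfies
$$d(ko^+,bo^+)\le C\lambda^{n},\qquad d(a^{-2n}k^{-1}o^-,b'o^-)\le C\lambda^{n}.$$
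In particular $k\in\Omega$. Thus the pair $(\tilde x'^+,(\widetilde{f^{2n}x'})^-)$ lies within $C\lambda^n$ of a fixed translate $\mathcal S'$ of $\mathcal S$ by an element of $G\times G$.

The pair of atoms $(\mathcal C_n(x'),\mathcal C_{-n}(f^{2n}x'))$ determines $\mathcal C_{2n}(x')$. By (2.3), it takes at least $e^{2nh-o(n)}$ values on $F$. By (3.2),
$$\nu\times\nu\{(y,y')\in E_1^2:\ d((\tilde y^+,\tilde y'^-),\mathcal S')\le C\lambda^n\}\ge e^{-o(n)}.\tag{3.3}$$

Now disintegrate along $\xi^+\times\xi^-$. Express $\mathcal S'$ in the chart $(u,v)\mapsto(\tilde yuo^+,\tilde y'vo^-)$, take logarithms, and project linearly to $\mathfrak l^+\times\mathfrak l^-$. The resulting set has bounded complexity and dimension less than $d^++d^-$. It therefore lies in the zero set of a polynomial of degree at most $D$ and norm one. Lemma 2.2 bounds the left side of (3.3) by $C\lambda^{\kappa n}$, a contradiction. ∎

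*Proof of Theorem 3.1.* Apply Proposition 3.5 with $R=R_0$, $2R_0$ and $4R_0$. We have
$$S_\sigma(l,2R_0l)\subset S_\sigma(l,R_0l)\cap S_\sigma(2l,2R_0l).$$
For $\sigma=\sigma(x)$ and large $l$, the three corresponding algebras $\mathfrak k^{nc}$ have the same dimension, so they coincide. Hence $\mathfrak k_{\sigma(x)}(l,Rl)^{nc}$ is eventually constant along $l=2^j$. Its limit $\mathfrak h_x$ is the same for the three values of $R$.

For large $l$, conjugation by $\gamma_1(x)$ maps $S_{\sigma(fx)}(l,4R_0l)$ into $S_{\sigma(x)}(2l,2R_0l)$. Therefore $\mathrm{Ad}(\gamma_1(x))\mathfrak h_{fx}=\mathfrak h_x$. By (R), the algebra $\mathrm{Ad}(\tilde x)^{-1}\mathfrak h_x$ is almost everywhere equal to a fixed $\mathfrak h$, normalized by $a$.

There are only countably many possible values of $\mathfrak h_x$. One of them, $\mathrm{Ad}(g_0)\mathfrak h$, is taken with positive probability. The invariant set $\Gamma g_0\mathrm N_G(H)$ then has positive, hence full, measure. This proves 1 and 2.

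By Lemma 3.3, the algebra $\mathfrak h_x$ fixes points arbitrarily close to $\sigma(x)$, so it fixes $\sigma(x)$. Hence $\mathfrak h\subset\mathfrak q$, which proves 3. ∎

### 3.3. Spanning measures

**Definition.** The measure $\nu$ is *spanning* if $h>0$ and Theorem 3.1 holds with $A\subset H$.

**Corollary 3.6.** *If $\pi_*\nu$ is not exceptional, then $\nu$ is spanning.*

*Proof.* The map $\pi$ is a compact group extension, so it preserves entropy and $h>0$. Some maximal split abelian subalgebra of $\mathfrak h$ commutes with $\log a$. It is a nonzero subspace of $\mathfrak a$, which settles the case $r=1$.

Let $r\ge2$, and suppose that $H\ne G$. By Margulis' arithmeticity theorem [Ma], there is an adjoint $\mathbb Q$-simple anisotropic group $\mathbf G$ such that $\mathbf G(\mathbb R)^\circ$ is the product of $G$ and a compact group, and $\Gamma$ is the projection of an arithmetic subgroup of $\mathbf G(\mathbb Q)$.

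Put $H_0=g_0Hg_0^{-1}$. By item 2 of Theorem 3.1, the smallest $\mathbb Q$-subgroup containing $H_0$ is proper. Its normalizer $\mathbf L$ is then also a proper $\mathbb Q$-subgroup. Let $L\subset G$ be the Zariski closure of the projection of $\mathbf L(\mathbb R)$. It is proper and contains $\Gamma\cap\mathrm N_G(H_0)$. The orbit $\Gamma L$ is compact by [BH], since $\mathbf L$ is anisotropic.

The map $\Gamma g\mapsto Lg$, for $g\in\mathrm N_G(H_0)g_0$, is well defined and equivariant. By Chevalley's theorem, $L\backslash G$ embeds equivariantly in a projective space. By (R), the map is almost everywhere equal to a coset $Lg_1$ fixed by $a$. Thus $\nu$ is carried by the closed orbit $\Gamma g_1(g_1^{-1}Lg_1)$, and $a\in g_1^{-1}Lg_1$. This makes $\pi_*\nu$ exceptional. ∎

## 4. The uncertainty principle

**Hypothesis of this section:** $\nu$ is spanning. We prove the conclusion of Theorem B, which suffices by Corollary 3.6.

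Put $H'=\mathrm N_G(H)^\circ$. Since $A\subset H$, the group $H'$ is the product of $H$ and a subgroup of $M$. By item 1 of Theorem 3.1, the leafwise measures are carried by countably many cosets of $H\cap U^\pm$. With item 3, this gives $L^\pm=H\cap U^\pm$.

The measure $\nu$ is carried by countably many pieces $x_0B$, where $B$ is a small ball in $H'$. We take each set $E$ inside one piece. Disintegrate the first variable of (1.1) along $\xi^-$ and the second along $\xi^+$. By Cauchy–Schwarz, it suffices to bound the operator
$$T\psi(v)=\int e^{i\Theta(v,u)}\psi(u)\,d\nu_y^+(u),\qquad\Theta(v,u)=\langle\zeta,\tau(v^{-1}gu)\rangle,$$
from $L^2(\nu^+_y)$ to $L^2(\nu_x^-)$, after restricting both variables to $E$. Here $y=xg$ with $g\in H'$ small, and the bound must be uniform in $x$ and $y$.

For atoms $I\subset\xi^-(x)$ and $J\subset\xi^+(y)$, let $T_{IJ}$ be the operator with the same kernel and the normalized measures on $I$ and $J$. Write
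$$\square\Theta=\Theta(v,u)-\Theta(v',u)-\Theta(v,u')+\Theta(v',u').$$

### 4.1. A single scale

**Lemma 4.1.** *There are $\theta<1$ and a set $\mathcal K$ with $\nu(\mathcal K)>0.95$ such that the following holds. For every large $|\zeta|$ there is an integer $n\ge c\log|\zeta|$ such that, for atoms $I,J$ of generations $i,j$:*

1. *if $i+j\ge n$, then $|\square\Theta|\le4\lambda^{i+j-n}$ on $I^2\times J^2$;*
2. *if $i+j=n$, and both $f^{-i}I$ and $f^jJ$ meet $\mathcal K$, then $\|T_{IJ}\|\le\theta$.*

*Proof.* On $L^-\times L^+$ put $\Psi_n(v,u)=\langle\zeta,\tau(v^{-1}a^nua^{-n})\rangle$. Expanding in exponential coordinates on a fixed polydisc gives
$$\Psi_n=\sum_{\chi}e^{-n\chi}\langle\zeta,\tau_\chi\rangle ,$$
where $\chi\ge|\log\lambda|$ runs over a discrete set of weights. Each $\tau_\chi$ is a polynomial, because $\tau$ is invariant under conjugation by $a$. Each vanishes when $u=e$ or $v=e$.

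The bilinear part of $\tau(v^{-1}u)$ is the $\mathfrak a$-component of $-[\log v,\log u]$. These components span $\mathfrak a$, because $\mathfrak a\subset\mathfrak h=\mathfrak l^-+\mathfrak l^++[\mathfrak l^-,\mathfrak l^+]$. So there is $\chi_0$ such that, for every $\zeta$, some $\langle\zeta,\tau_\chi\rangle$ with $\chi\le\chi_0$ has norm at least $c|\zeta|$.

Let $\|\Psi_n\|$ be the sum of the suprema of its monomials on the polydisc. Then $\|\Psi_{n+1}\|\le\lambda\|\Psi_n\|$. The terms with $\chi>\chi_0$ contribute a proportion of the norm that tends to zero as $n\to\infty$, uniformly in $\zeta$.

Let $n$ be the first integer with $\|\Psi_n\|\le1$. For large $|\zeta|$ we have $n\ge c\log|\zeta|$ and $\|\Psi_n\|\ge c$. Moreover, as $|\zeta|\to\infty$, the function $\Psi_n$ approaches a fixed compact set $\mathcal Q$ of nonzero polynomials vanishing on both axes.

Choose $v_0\in I$ and $u_0\in J$, and parametrize the atoms by $v_0a^{-i}va^i$ and $u_0a^jua^{-j}$. Decompose $v_0^{-1}gu_0=w^+zw^-$ with $w^\pm\in L^\pm$ and $z\in Z\cap H'$. Define $\bar v\in L^-$ and $\bar u\in L^+$ by
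$$v^{-1}(a^iw^+a^{-i})\in U^+Z\,\bar v^{-1},\qquad z(a^{-j}w^-a^j)u\in\bar u\,ZU^- .$$
The transformation rule for $\tau$ shows that, in these parameters,
$$\Theta=\Psi_{i+j}(\bar v,\bar u)+(\text{a function of }v)+(\text{a function of }u).$$
This proves 1.

For 2, note that $v\mapsto\bar v$ and $u\mapsto\bar u$ are rational local diffeomorphisms belonging to a fixed compact family. By Lusin's theorem, choose a compact $\mathcal K$ on which $\nu^\pm_x$ depend continuously on $x$ and satisfy Lemma 2.1. Take $v_0$ and $u_0$ whose iterates lie in $\mathcal K$. We have
$$\|T_{IJ}\|^4\le\mathrm{tr}\big((T_{IJ}T_{IJ}^*)^2\big)=\int\cos(\square\Theta).$$

Replace $\Psi_n$ by some $q\in\mathcal Q$. Then $\square\Theta$ becomes a nonconstant rational function on $(L^-)^2\times(L^+)^2$. By Lemma 2.1 and Fubini's theorem, its level sets are null, so the integral is less than 1. The integral depends continuously on $q$, on the changes of variables, and on the two points of $\mathcal K$. Compactness gives a uniform bound, which persists for $\Psi_n$ when $|\zeta|$ is large. ∎

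### 4.2. Induction on scales

Fix a large integer $m$, and put $\beta=\lambda^{m/2}$. For a function $F$ on an atom $I$ of generation $i$, let $[F]_I$ be the least constant such that
$$|F(v)-F(v')|\le[F]_I\,\lambda^{i'-i}$$
whenever $v,v'$ lie in a common atom of generation $i'\ge i$. Put $\|F\|_I=\sup_I|F|+\beta^{-1}[F]_I$.

Choose a point $u_J$ in each unstable atom $J$, and define
$$F_J(v)=\frac1{\nu_y^+(J)}\int_Je^{i(\Theta(v,u)-\Theta(v,u_J))}\psi(u)\,d\nu^+_y(u).$$

**Lemma 4.2.** *Let $I,J$ have generations $i+j=n$. Let $I'\subset I$ and $J'\subset J$ be random sub-atoms of generations $i+m$ and $j+m$, chosen according to their measures. Then, with $C$ independent of $m$,*
$$\mathbb E\,\|F_J\|_{I'}^2\le(\|T_{IJ}\|+C\beta)^2\;\mathbb E\,\|F_{J'}\|_I^2 .$$

*Proof.* Put $R^2=\mathbb E\|F_{J'}\|^2_I$. We have
$$F_J=\mathbb E\big(e^{i(\Theta(\cdot,u_{J'})-\Theta(\cdot,u_J))}F_{J'}\big).$$
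Lemma 4.1(1) gives $[F_J]_I\le5R$, so $[F_J]_{I'}\le5\beta^2R$. Hence $\|F_J\|_{I'}\le|F_J(v)|+10\beta R$ for every $v\in I'$.

Fix $v_I\in I$. In the formula for $F_J$, replace $F_{J'}(v)$ by $F_{J'}(v_I)$, with an error of at most $\beta\|F_{J'}\|_I$. Next replace $\Theta(v,u_{J'})$ by $\Theta(v,u)-\Theta(v_I,u)+\Theta(v_I,u_{J'})$, with an error of at most $4\beta^2$, and average over $u\in J'$. This gives
$$e^{i\Theta(v,u_J)}F_J(v)=T_{IJ}\psi'(v)+O(\beta R),\qquad\|\psi'\|_{L^2(J)}\le R.$$
Take norms in $L^2(I)$. ∎

*Proof of Theorem B.* Put $\chi(I)=1$ if $f^{-i}I$ meets $\mathcal K$, and $\chi(I)=0$ otherwise. Define $\chi(J)$ in the same way, using $f^jJ$. By Lemma 4.1(2), the factor in Lemma 4.2 satisfies
$$\|T_{IJ}\|+C\beta\le(1+C'\beta)\,\theta^{\chi(I)+\chi(J)-1}.$$

Fix a residue $i_0\in[0,m)$. Let $i_k=i_0+km$, and let $s$ be the number of $k\ge0$ with $i_k\le n$. Consider the stable generations $i_k$ and the unstable generations $n-i_k$, for $0\le k<s$.

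For any atom, let $w$ be $\theta^{-1}$ raised to the number of its ancestors in these earlier generations that have $\chi=1$. For a point, define $w$ in the same way, counting all $s$ generations. Put
$$Q_k=\sum_{I,J}\nu_x^-(I)\,\nu_y^+(J)\,w(I)^2\,w(J)^{-2}\,\|F_J\|_I^2,$$
where $I$ has generation $i_k$ and $J$ has generation $n-i_k+m$. Lemma 4.2 gives
$$Q_{k+1}\le\big((1+C'\beta)/\theta\big)^2\,Q_k .$$
By Lemma 4.1(1), $Q_0\le25\,\|w^{-1}\psi\|_2^2$. By Cauchy–Schwarz, $Q_s\ge\|w\,T\psi\|_2^2$.

Restrict both variables to sets on which $w\ge\theta^{-2s/3}$. The norm of $T$ is then at most $5\big((1+C'\beta)\theta^{1/3}\big)^s$. We fix $m$ so large that this is at most $5\theta^{s/4}$.

Finally, choose the sets $E$ so that the forward and backward orbits of their points visit $\mathcal K$ with frequency at least $0.9$ over all times longer than some $n_E$. For large $n$, each such point satisfies $w\ge\theta^{-2s/3}$ for more than half of the residues $i_0$. So any two points have a suitable residue in common.

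Split each variable into at most $2^m$ sets according to its suitable residues. The restricted operator has norm at most $C\,4^m\theta^{n/4m}\le C|\zeta|^{-\kappa}$. The exponent $\kappa$ does not depend on $E$, and bounded values of $\zeta$ are absorbed in $C_E$. ∎

We call a Borel set of diameter less than $\rho$ that satisfies (1.1) a *block*. Subsets of blocks are blocks.

## 5. Gluing orbits

**Standing hypotheses for the rest of the article:** $\varphi$ is $\alpha$-Hölder on $X$, with $\alpha\le1$, and is normalized so that $P(\varphi)=0$. We lift $\varphi$ to $Y$, which does not change the pressure. The measure $\nu$ is a spanning ergodic equilibrium state on $Y$, so $\int\varphi\,d\nu=-h$.

Fix $k$ with $(k-1)\kappa>r+1$. For small $\delta>0$, let $n_\delta$ be the least integer with $\lambda^{n_\delta}\le\delta^2$.

### 5.1. The distribution of the center displacement

**Lemma 5.1.** *Let $E_0,\dots,E_k$ be blocks, and let $F_i=E_{i-1}\cap f^{-n}E_i$. For $p$ and $q$ within $\rho_0/2$ of $E_0$ and $E_k$ respectively, define on $F_1\times\dots\times F_k$*
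$$\Sigma_{p,q}=\tau(p,x_1)+\sum_{i=1}^{k-1}\tau(f^nx_i,x_{i+1})+\tau(f^nx_k,q).$$
*The image of $\nu^k$ under $\Sigma_{p,q}$ has a density $D_{p,q}(t)$ that is bounded and locally Lipschitz in $(p,q,t)$, uniformly in $n$.*

*Proof.* The Fourier transform of the image is a matrix coefficient of a product of $k-1$ operators. Their kernels are $e^{i\langle\zeta,\tau(f^nx,y)\rangle}$ on $F_i\times F_{i+1}$. By (1.1) and the invariance of $\nu$, each has norm at most $C(1+|\zeta|)^{-\kappa}$. Differentiating in $p$, $q$ or $t$ costs a factor $C|\zeta|$. Since $(k-1)\kappa>r+1$, Fourier inversion gives the result. ∎

**Proposition 5.2** (bridges). *Fix a nonempty open set $O\subset Y$. For small $\delta$ there is $\ell\le|\log\delta|^2$ such that, for all $x,y\in Y$, there is a finite set $\mathcal B(x,y)\subset xU^+_\rho$ with the following properties.*

1. *Each $b\in\mathcal B(x,y)$ satisfies $f^\ell b\in yzU^-_\rho$ for some $z\in Z$ with $d(z,e)\le\rho$ and $|\tau(z)|\le\delta$.*
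2. *The points of $\mathcal B(x,y)$ have different $\ell$-codes, and each visits $O$ before time $\ell$.*
3. *$\sum_{b}e^{S_\ell\varphi(b)}\ge\delta^{\,r+o(1)}$ as $\delta\to0$, uniformly in $x$ and $y$.*

*Proof.* It suffices to obtain, for each $\eta>0$, the lower bound $\delta^{r+\eta}$ with $\ell\le C_\eta|\log\delta|$.

Let $\epsilon$ be small in terms of $\eta$. Take a block $E$ of positive measure and diameter less than $\epsilon$, on which (2.3) holds and $\frac1nS_n\varphi\to-h$ uniformly. Fix $x_0\in E$. By Khintchine's recurrence theorem, there is $n\in[n_\delta,n_\delta+C]$ such that $F=E\cap f^{-n}E$ has measure at least $\nu(E)^2/2$. We apply Lemma 5.1 with every $E_i$ equal to $E$.

The values of $\Sigma_{x_0,x_0}$ have size $O(\epsilon)$. So $D_{x_0,x_0}(t_0)\ge c$ at some $t_0=O(\epsilon)$. For $q_0=x_0\exp(-t_0)$ we get $D_{x_0,q_0}(0)\ge c$. Hence there is $\epsilon'\in(0,\epsilon)$, independent of $n$, such that
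$$D_{p,q}(t)\ge c/2\qquad\text{whenever } d(p,x_0),\ d(q,q_0),\ |t|\le\epsilon'.$$

The groups $U^\pm$ act minimally on $Y$ [V]. So for a large $m$, independent of $x$, $y$ and $n$, we can choose such points with
$$p\in f^m(xU^+_{\rho/2}),\qquad q\in f^{-m}(yU^-_{\rho/2}).$$
Using minimality twice, we can also place $f^{-\lfloor m/2\rfloor}p$ well inside $O$. Put $\ell=kn+2m$.

Given $(x_1,\dots,x_k)\in F^k$, set $x_{k+1}=q$ and $p_1=p$. Define inductively
$$x_i=p_iu_iz_iv_i,\qquad p_{i+1}=f^n(p_iu_i),$$
with $u_i\in U^+$, $z_i\in Z$ and $v_i\in U^-$. The point $p_{i+1}$ lies within $C\lambda^n$ of $f^nx_i\cdot z_i^{-1}$. Therefore all the factors have size $O(\epsilon)$, and
$$\tau(z_{i+1})=\tau(z_i)+\tau(f^nx_i,x_{i+1})+O(\lambda^n).$$
Thus $\tau(z_{k+1})=\Sigma_{p,q}+O(\delta^2)$.

The point $b=f^{-kn-m}(p_{k+1}u_{k+1})$ lies in $xU^+_\rho$ and visits $O$. It satisfies 1 whenever $|\Sigma_{p,q}|\le\delta/2$. This holds for a set of tuples of measure at least $c'\delta^r$.

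During $[m,m+kn]$, the orbit of $b$ follows those of the $x_i$ within $O(\epsilon)$. Hence
$$S_\ell\varphi(b)\ge-kn\big(h+C\epsilon^\alpha+o(1)\big),$$
where $C$ does not depend on $\epsilon$. The code of $b$ also almost determines the codes of the $x_i$. By (2.3), each code of $b$ comes from a set of tuples of measure at most $e^{-knh+o(n)}$.

Keep one point $b$ for each code. The sum in 3 is at least $\delta^re^{-kn(C\epsilon^\alpha+o(1))}$. This exceeds $\delta^{r+\eta}$ when $\epsilon$ is small, since $kn=O(|\log\delta|)$. ∎

### 5.2. Free energy

Take a partition of $X$ into sets of diameter at most $\delta$, such that each $\delta$-ball meets at most $C$ of them. Let $\mathcal Q_\delta$ be its pullback to $Y$. For $N\ge2n_\delta$ put
$$\mathcal D_N=\mathcal C_N\vee f^{-\lfloor N/2\rfloor}\mathcal Q_\delta .$$

Call $x$ and $x'$ *$(N,\delta)$-close* if they are $N$-close and $|\tau(x,x')|\le C\delta$. The following facts are consequences of (2.1).

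- Points in one atom of $\mathcal D_N$ are $(N,\delta)$-close.
- The points $(N,\delta)$-close to a given point meet boundedly many atoms of $\mathcal D_N$.
- If $x,x'$ are $(N,\delta)$-close, then $d(\pi f^jx,\pi f^jx')\le C\delta$ for $n_\delta\le j\le N-n_\delta$.
- If moreover $N\le\delta^{-\alpha}$, then $|S_N\varphi(x)-S_N\varphi(x')|\le C$.

Define the *free energy* of a random point $w\in Y$ by
$$\mathcal E_N(w)=\mathsf H(\mathcal D_N(w))+\mathbb E\,S_N\varphi(w)-r|\log\delta| .$$

**Proposition 5.3.** *If $w$ has law $\nu$, then $\mathcal E_N(w)\ge-o(|\log\delta|)$, uniformly in $N\ge2n_\delta$.*

*Proof.* Write $n=n_\delta$. We must show that $\mathsf H(\mathcal D_N)\ge Nh+(r-o(1))|\log\delta|$.

*The case $N=2n$.* Given $\eta>0$, take finitely many disjoint blocks of total measure greater than $1-\eta$. Let $\mathcal C'_n$ be the refinement of $\mathcal C_n$ that also records the blocks visited at times $0$ and $n$. Let $\mathcal U$ be the set of $x$ such that:

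- $f^{in}x$ lies in one of the blocks, for $0\le i\le k$;
- $\nu(\mathcal C'_n(f^{in}x))\ge e^{-n(h+\eta)}$, for $0\le i<k$;
- the points $(k+2)n$-close to $x$ have $\nu_x^+$-measure at most $e^{-(k+2)nh+\eta n}$.

By (2.2), $\nu(\mathcal U)\ge1-(k+2)\eta$ for large $n$.

Fix $D\in\mathcal D_{2n}$, an atom of $\xi^+$, and a sequence of $k+1$ blocks. Consider the points $x\in\mathcal U\cap f^{-kn}D$ that lie in this atom and visit these blocks. Choose one of them, $p$, and put $q=f^{kn}p$. To each such $x$ associate the product
$$\Pi(x)=\prod_{i=1}^k\mathcal C'_n(f^{(i-1)n}x).$$

For $(x_i)\in\Pi(x)$, put $t_i=\tau(f^{(i-1)n}x,x_i)$. By (2.1),
$$\tau(p,x_1)=t_1,\qquad\tau(f^nx_i,x_{i+1})=t_{i+1}-t_i+O(\lambda^n),\qquad\tau(f^nx_k,q)=-t_k+O(\delta).$$
Thus $|\Sigma_{p,q}|\le C\delta$ on $\Pi(x)$. Distinct products are disjoint, so by Lemma 5.1 there are at most $C\delta^re^{kn(h+\eta)}$ of them.

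Two of our points with the same product are $(k+2)n$-close. Summing over the sequences of blocks and integrating over the atoms, we obtain
$$\nu(\mathcal U\cap f^{-kn}D)\le C\delta^re^{-2nh+(k+1)\eta n}.$$
Hence
$$\mathsf H(\mathcal D_{2n})\ge\nu(\mathcal U)\big(2nh+r|\log\delta|-(k+1)\eta n-C\big).$$
Since $k$ does not depend on $\eta$, this proves the claim.

*The general case.* Put $j=\lfloor N/2\rfloor-n$ and $j'=N-j-2n$. The partition $\mathcal D_N$ almost determines three pieces of data: the code on $[0,j]$, the atom of $f^{-j}\mathcal D_{2n}$, and the code on $[j+2n,N]$.

The middle piece is almost determined by the unstable horosphere of the lift at time $j+2n$. By (2.4), the last piece therefore has entropy at least $j'h-C$ conditionally on the middle one.

The middle and last pieces together are almost determined by the stable horosphere of the lift at time $j$. So the first piece has entropy at least $jh-C$ conditionally on both. The chain rule finishes the proof. ∎

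**Proposition 5.4.** *For every random point $w$ we have $\mathcal E_N(w)\le o(|\log\delta|)$, uniformly in $w$ and in $2n_\delta\le N\le\delta^{-\alpha}$.*

*Proof.* Choose a point $y_D$ in each $D\in\mathcal D_N$, and put $\mathcal Z=\sum_De^{S_N\varphi(y_D)}$. By Jensen's inequality, it suffices to show that $\mathcal Z\le\delta^{-r-o(1)}$.

Fix $x_0$. For $i=1,\dots,j$, choose successively an atom $D_i$ and a bridge $b_i\in\mathcal B(x_{i-1},y_{D_i})$, and put $x_i=f^{\ell+N}b_i$. To this sequence of choices associate the point $y=f^{-(j-1)(\ell+N)}b_j$.

Every later correction is made along an unstable leaf. So, in the $i$-th period, the orbit of $y$ follows that of $b_i$ with zero center displacement. After the bridge, it is $(N,\delta)$-close to $y_{D_i}$. Proposition 5.2(3) gives
$$\sum_{\text{sequences}}e^{S_{j(\ell+N)}\varphi(y)}\ge\big(C^{-1}\delta^{r+o(1)}\mathcal Z\big)^j.$$

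A Bowen ball of radius $\delta$ and length $j(\ell+N)$ almost determines each $D_i$ and the code of each $b_i$. By Proposition 5.2(2), it contains the points of at most $C^j$ sequences. Selecting points in order of decreasing weight, we obtain a $(j(\ell+N),\delta)$-separated set of weight at least $(C^{-2}\delta^{r+o(1)}\mathcal Z)^j$. Let $j\to\infty$. Since $P(\varphi)=0$, the base of this power is at most 1. ∎

## 6. Uniqueness and the Bernoulli property

Let $\nu_1,\nu_2$ be spanning ergodic equilibrium states on $Y$, possibly equal, and put $\mu_i=\pi_*\nu_i$. We take $\mathcal P$ adapted to both. We will show that $\mu_1=\mu_2$, and that this measure is Bernoulli and has full support. By Corollary 3.6, applied to ergodic lifts, this proves Theorem A.

### 6.1. The junction is undetectable

Fix an even integer $K\ge100$. Put $N=4K^J$ and $\delta=N^{-2/\alpha}$, and let $J\to\infty$.

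Choose independently a uniform integer $T\in[K^J,2K^J)$, a point $x$ of law $\nu_1$, and a point $y$ of law $\nu_2$. Put $T'=N-T-\ell$. Let $x^*$ and $y^*$ be fixed representatives of the atoms $\mathcal D_T(x)$ and $\mathcal D_{T'}(y)$. Choose $b\in\mathcal B(f^Tx^*,y^*)$ with probability proportional to $e^{S_\ell\varphi(b)}$, and put $w=f^{-T}b$.

Then $w$ is $(T,\delta)$-close to $x$, and $f^{T+\ell}w$ is $(T',\delta)$-close to $y$.

**Proposition 6.1.** $\mathsf I(T;\mathcal D_N(w))=o(\log N)$.

*Proof.* Given $T$, the atom $\mathcal D_N(w)$ almost determines $(x^*,y^*,b)$. Also, $S_N\varphi(w)$ differs by $O(1)$ from $S_T\varphi(x)+S_\ell\varphi(b)+S_{T'}\varphi(y)$.

By Proposition 5.3, each of $x$ and $y$ contributes entropy plus expected energy at least $(r-o(1))|\log\delta|$. Conditionally on them, the bridge contributes $\log\sum_be^{S_\ell\varphi(b)}\ge-(r+o(1))|\log\delta|$. Hence
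$$\mathsf H(\mathcal D_N(w)\mid T)+\mathbb E\,S_N\varphi(w)\ge(r-o(1))|\log\delta| .$$
Subtract this from the upper bound of Proposition 5.4. ∎

Let $\mathcal R$ be a finite partition of $X$ such that the $s$-neighborhood of its boundary has measure $O(s)$ for both $\mu_i$. Balls of typical radii give such partitions with arbitrarily small diameter.

Let $w^*$ be the representative of $\mathcal D_N(w)$, and put $W_j=\mathcal R(\pi f^jw^*)$. Conditionally on any value of $T$, with probability $1-O(N\delta)$,
$$W_j=\begin{cases}\mathcal R(\pi f^jx),&n_\delta\le j\le T-n_\delta,\\[2pt] \mathcal R(\pi f^{j-T-\ell}y),&T+\ell+n_\delta\le j\le N-n_\delta.\end{cases}\tag{6.1}$$

Write $T=K^J+\sum_{i<J}T_iK^i$ in base $K$. By the chain rule and Proposition 6.1,
$$\sum_{i<J}\mathsf I(T_i;W\mid T_{i+1},\dots,T_{J-1})=o(J).$$
Pinsker's inequality now gives the following.

**(∗)** For all but $o(J)$ indices $i\in[J/2,J)$, there is a value of the higher digits for which the conditional laws of $W$ given $T_i=0,\dots,K-1$ are within $o(1)$ of one another in total variation.

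For such an index put $n=K^i$, so that $n\gg\ell+n_\delta$. Shift the origin of time so that $T\in[T_in,(T_i+1)n)$.

### 6.2. Uniqueness and full support

By (6.1), the symbol $W_{2n}$ has law $\mu_2|_{\mathcal R}$ when $T_i=0$, and law $\mu_1|_{\mathcal R}$ when $T_i=K-1$, up to errors $o(1)$. By (∗), the two measures agree on $\mathcal R$. Since $\mathcal R$ can be arbitrarily fine, $\mu_1=\mu_2$. Call this measure $\mu$.

Suppose that $\mu$ does not have full support. Choose $O$ in Proposition 5.2 so that $\pi(O)$ is at positive distance from the support. Among the times in $[n_\delta,N-n_\delta]$, the orbit of $\pi w^*$ comes close to $\pi(O)$ at some time in $[T,T+\ell]$. It stays near the support outside $[T-n_\delta,T+\ell+n_\delta]$. So $\mathcal D_N(w)$ determines $T$ up to $O(\log^2N)$. This gives $\mathsf I(T;\mathcal D_N(w))\ge\log N-O(\log\log N)$, contradicting Proposition 6.1.

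### 6.3. Bernoulli processes

Let $\omega_j=\mathcal R\circ f^j$ be the stationary process defined by $\mu$. It is *very weak Bernoulli* if, for each $\epsilon>0$, there is $m'$ such that the conditional law of $\omega_{[0,m')}$ given the past is on average within $\epsilon$ of its law in the $\bar d$-distance. By Ornstein's theorems [O], such a process is isomorphic to a Bernoulli shift, and an increasing limit of Bernoulli factors is Bernoulli. It therefore suffices to verify this property for every $\mathcal R$ as above of small diameter.

By (2.1), $f$ is entropy expansive. So the process $\omega$ has entropy $h=h_\mu(f)$ [Bo2]. The numbers
$$e_j=\mathsf H(\omega_0\mid\omega_{[-j,0)})-h$$
decrease to zero.

The partition $\mathcal D_N$ determines $\omega_{[n_\delta,N-n_\delta]}$ with error probability $O(N\delta)$. Fano's inequality and Proposition 5.4 give
$$\sum_{j<N}e_j=\mathsf H(\omega_{[0,N)})-Nh\le C\log N,$$
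with $C$ independent of $K$.

For each $i<J$ put $m=K^{i+1}/2$. We have $me_m\le2\sum_{m/2\le j<m}e_j$, and these ranges of summation are disjoint for different $i$. Hence at least half of the indices $i\in[J/2,J)$ satisfy
$$me_m\le C\log K .$$
Choose one that also satisfies (∗), and put $m'=\lfloor\sqrt K\rfloor\,n$.

When $T_i=0$, the block $W_{[2n,Kn)}$ has the law of the process $\omega$, up to $o(1)$. When $T_i=K/2+3$, the blocks $W_{[2n,(K/2+2)n)}$ and $W_{[(K/2+5)n,Kn)}$ are independent, again up to $o(1)$. By (∗), the blocks $\omega_{[-m,0)}$ and $\omega_{[3n,m')}$ are therefore independent up to $o(1)$ in total variation.

The remote past adds little information:
$$\mathsf I\big(\omega_{[0,m')};\,\omega_{(-\infty,-m)}\mid\omega_{[-m,0)}\big)=\sum_{j<m'}e_{m+j}\le m'e_m\le\frac{C\log K}{\sqrt K}.$$
By Pinsker's inequality, the average $\bar d$-distance between the law of $\omega_{[0,m')}$ and its conditional law given the whole past is at most
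$$o(1)+C\Big(\frac{\log K}{\sqrt K}\Big)^{1/2}+\frac{3}{\lfloor\sqrt K\rfloor}.$$
The last term accounts for the first $3n$ symbols. Choose $K$ large, and then $J$ large. The process is very weak Bernoulli, and Theorem A is proved. ∎

## 7. Applications and concluding remarks

*Proof of Corollary A.* Let $xL$ be a closed orbit with $a\in L$. If $\pi(xL)$ has nonempty interior, then $\mathfrak l+\mathfrak m=\mathfrak g$. Since $\mathfrak l$ is $\mathrm{Ad}(a)$-invariant, it then contains $\mathfrak u^\pm$, and these generate $\mathfrak g$. So an ergodic measure with positive entropy and full support is not exceptional, which gives the first claim.

Equilibrium states exist because $f$ is entropy expansive, and their ergodic components are again equilibrium states. The second claim follows. ∎

*Proof of Corollary B.* For $r=1$, the exceptional measures are exactly those of zero entropy. In the division algebra case, every proper connected $\mathbb Q$-subgroup is a torus [GG]. Item 2 of Theorem 3.1 then forces $H=G$. In both cases every ergodic measure of positive entropy on $Y$ is spanning, and Section 6 applies. The inequality $P(\varphi)>\max_\mu\int\varphi\,d\mu$ excludes equilibrium states of zero entropy. ∎

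**Remark.** Sections 5 and 6 use only the identity component of $M$. For split groups such as $\mathrm{SL}_n(\mathbb R)$ modulo its center, they therefore apply to all Hölder potentials on $\Gamma\backslash G$ itself.

We end with two questions.

**Question 1.** Can a Hölder potential on $X$ have an exceptional equilibrium state? If not, Theorem A extends the Sinai–Ruelle–Bowen theorem to these maps without any qualification.

**Question 2.** Does Theorem A hold for singular elements $a\in A$? The center displacement then takes values in a nonabelian group, and (1.1) would need an operator-valued form.
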